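\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\operatorname{Mod}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\bdry}{\partial}
\newcommand{\DT}[1]{t_{#1}}

\begin{document}

\title{Flat Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a Lefschetz fibration flat if the complement of its critical points
has a smooth foliation transverse to the fibers. We prove that a Lefschetz
fibration of genus $g\geq2$, over any closed oriented surface, is flat
whenever two consecutive vanishing cycles are equal and nonseparating.
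For $g\geq3$ it is also enough that they are disjoint with connected
complement. The rest of the monodromy is arbitrary. In particular, the
pencils of high degree on any complex projective surface give flat
fibrations. We also show that every Lefschetz fibration of genus $g\geq2$
becomes flat after two blow-ups, and that every genus-$g$ surface bundle
over a surface has a flat connection on the complement of two points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$, let
$\Diff(\Sigma_g)$ be its group of orientation-preserving $C^\infty$
diffeomorphisms, and let $\M(\Sigma_g)$ be its mapping class group. Maps
are composed from right to left, $[A,B]=ABA^{-1}B^{-1}$, and $\DT{c}$ is
the class of the right-handed Dehn twist about $c$.

Throughout, $f\colon X\to\Sigma_h$ is a genus-$g$ Lefschetz fibration over
a closed oriented surface of genus $h\geq0$, with $\ell\geq0$ critical
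points lying in distinct fibers. A choice of generators for the
fundamental group of the set of regular values gives a monodromy
factorization
\begin{equation}\label{eq:factorization}
 \DT{c_1}\cdots\DT{c_\ell}\,[A_1,B_1]\cdots[A_h,B_h]=1
 \qquad\text{in }\M(\Sigma_g).
\end{equation}
We do not require relative minimality. By a \emph{blow-up} of $f$ we mean
a blow-up at a point of a regular fiber. It adds a nullhomotopic vanishing
cycle, which can be put anywhere in \eqref{eq:factorization}.

Away from its critical points $f$ is a submersion. We call $f$
\emph{flat} if this submersion has an integrable connection, that is, a
smooth 2--dimensional foliation transverse to the fibers. The foliation
must be defined along the singular fibers too, except at their nodes.
This is equivalent to a lifting property. Call a diffeomorphism an
\emph{annular twist} about $c$ if it is supported in an embedded annulus
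with core isotopic to $c$ and represents the right-handed generator of the
mapping class group of that annulus. Then $f$ is flat exactly when
\eqref{eq:factorization} lifts to an identity
\begin{equation}\label{eq:lift}
 \tau_1\cdots\tau_\ell\,[a_1,b_1]\cdots[a_h,b_h]=1
 \qquad\text{in }\Diff(\Sigma_g),
\end{equation}
where $\tau_i$ is an annular twist about $c_i$ and $a_j,b_j$ represent
$A_j,B_j$; see Lemma~\ref{lem:dictionary}.

For $\ell=0$ this is the usual notion of a flat surface bundle, and it is a
well-known question whether every surface bundle over a surface is flat
\cite{KotschickMorita2005,MannTshishiku2019}. The projection
$\Diff(\Sigma_g)\to\M(\Sigma_g)$ does not split
\cite{Morita1987,Markovic2007,MarkovicSaric2008}, so relations need not
lift all at once. Kotschick and Morita \cite{KotschickMorita2005} showed
that any surface bundle over a surface becomes flat after a fiber sum with
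a trivial bundle over a base of large enough genus.

Our main result shows that two suitable critical points make a fibration
flat, with no change of base and no condition on the other factors in
\eqref{eq:factorization}.

\begin{theorem}\label{thm:main}
Let $f\colon X\to\Sigma_h$ be a Lefschetz fibration of genus $g\geq2$.
Then $f$ is flat if it has a monodromy factorization
\eqref{eq:factorization} satisfying one of the following:
\begin{enumerate}
\item[(a)] $c_1=c_2$, and this curve is nonseparating;
\item[(b)] $g\geq3$, and $c_1,c_2$ are disjoint with connected complement;
\item[(c)] $c_2$ is nullhomotopic, and $c_1$ is nonseparating or
nullhomotopic.
\end{enumerate}
\end{theorem}

Case (c) can always be reached by blowing up.

\begin{corollary}\label{cor:blowup}
Every Lefschetz fibration of genus $g\geq2$ becomes flat after two
blow-ups, and after one if it has a nonseparating vanishing cycle. Hence
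every closed symplectic 4--manifold has a blow-up which is the total space
of a flat Lefschetz fibration over $S^2$.
\end{corollary}

Cases (a) and (b) apply to large classes of relatively minimal fibrations.
Part (iii) below uses the fibrations of Baykur and Hirose
\cite{BaykurHirose2026}, whose monodromy extends over a handlebody.

\begin{corollary}\label{cor:examples}
\leavevmode
\begin{enumerate}
\item[(i)] Let $L$ be an ample line bundle on a smooth complex projective
surface. For all large $k$, blowing up the base locus of a Lefschetz
pencil in $|kL|$ gives a flat Lefschetz fibration.
\item[(ii)] If a Lefschetz fibration of genus $g\geq2$ has a nonseparating
vanishing cycle, its untwisted fiber sum with itself is flat.
\item[(iii)] For all $g,h\geq3$ there is a relatively minimal,
nonholomorphic, flat genus-$g$ Lefschetz fibration over $\Sigma_h$ with
handlebody monodromy and two critical points.
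\end{enumerate}
\end{corollary}

For surface bundles, the same argument confines the failure of flatness to
two points.

\begin{corollary}\label{cor:bundles}
Let $X\to\Sigma_h$ be an oriented $\Sigma_g$--bundle, $g\geq2$, and let
$p,q\in X$ lie in different fibers. Then $X\setminus\{p,q\}$ has a smooth
2--dimensional foliation transverse to the fibers.
\end{corollary}

We are not able to remove these two points, so the flatness question for
surface bundles is not settled here. Nor do we know whether the hypothesis
on $c_1,c_2$ in Theorem~\ref{thm:main} is necessary.

If the factors of \eqref{eq:factorization} are lifted arbitrarily, their
product is isotopic to the identity, and so is a product of
diffeomorphisms supported in disks. By Bowden, Hensel and Webb
\cite{BowdenHenselWebb2022}, there is no bound on the number of disks
needed. We therefore choose the lifts geometrically, so that their product
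preserves a filling graph. The errors along the edges then go into one
twist and the errors in the faces into another. The tools are classical:
the uniqueness of minimal position \cite{FarbMargalit2012}, the sparseness
of simple geodesics due to Birman and Series \cite{BirmanSeries1985}, and
the fact that a vector field tangent to a nonorientable lamination has a
zero.

\section{Flat connections and factorizations}

\begin{lemma}\label{lem:dictionary}
The fibration $f$ is flat if and only if \eqref{eq:factorization} has a
lift of the form \eqref{eq:lift}.
\end{lemma}

\begin{proof}
Suppose $f$ is flat. Regular fibers are compact, so the foliation has a
holonomy representation over the regular values. Near a singular fiber,
the foliation trivializes the complement of a small neighborhood of the
node. The holonomy of a small loop around the critical value is thus an
annular twist, and we obtain \eqref{eq:lift}.

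For the converse, we first work over a small disk $D$ around a critical
value $0$. Write $t=f(z_1,z_2)=z_1z_2$ near the node, and put
\[
 Z=\{\,|z_1|\leq2|z_2|,\ |z_2|\leq2|z_1|\,\}\subset f^{-1}(D).
\]
This closed set meets the singular fiber only in the node, and every other
fiber in an annulus. On the region $|z_1|>2|z_2|$, the functions $t$ and
$\zeta=z_1(|z_1|^4-4|t|^2)$ are smooth coordinates, with $\zeta$ ranging
over a punctured disk. There are similar coordinates on $|z_2|>2|z_1|$.
Together they extend to a trivialization of $f^{-1}(D)\setminus Z$ over
$D$. For $t\neq0$, the polar coordinates of $\zeta$ extend smoothly across
$\bdry Z$.

Over $D\setminus\{0\}$, then, $Z$ is an annulus bundle, trivialized near
its boundary, whose monodromy is one right-handed twist. Relative to its
boundary it is isomorphic to the suspension of any diffeomorphism of the
annulus in this class. Put the suspension foliation on $Z$ and the product
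foliation on its complement. This gives an integrable connection on
$f^{-1}(D)$ minus the node. Its holonomy can be any given annular twist
about the vanishing cycle, up to conjugation by a diffeomorphism isotopic
to the identity.

Let $X^\circ$ be the part of $X$ over the complement of these disks. The
identity \eqref{eq:lift} defines a flat bundle with the same monodromy as
$X^\circ$, and so isomorphic to it. Near each boundary circle we also have
an isomorphism which preserves the connections and is in the same isotopy
class on a fiber. These two isomorphisms are fiberwise isotopic, since the
identity component of $\Diff(\Sigma_g)$ is contractible
\cite{EarleEells1969}. Hence the connections can be glued.
\end{proof}

\begin{remark}\label{rem:point}
The construction also applies at a regular point. In coordinates $(t,z)$
with $f(t,z)=t$, take $Z=\{|z|\leq|t|\}$ and $\zeta=z(|z|^2-|t|^2)$. We
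obtain an integrable connection on $f^{-1}(D)$ minus the point, whose
holonomy is any given diffeomorphism supported in a disk.
\end{remark}

\section{Realizing one factor}\label{sec:one}

Fix a hyperbolic metric on $\Sigma_g$. In this section curves are simple,
closed and essential. A lift of a mapping class $s$ acts on
$\bdry\HH^2$, so it carries the lifts of a curve $x$ to the lifts of any
curve $x'$ in the class $s(x)$. We use the fact that a pair of nonisotopic
curves in minimal position is determined up to ambient isotopy by the two
isotopy classes \cite[Lemma~2.9]{FarbMargalit2012}.

A \emph{step} from $x$ to $x'$ consists of such a class $s$, together with
finitely many \emph{marked points} on $x$ and on $x'$. The arcs between
marked points are \emph{gaps}. Each lift $\tilde s$ will give an
order-preserving correspondence between the marked points, and hence the
gaps, of a lift $\tilde x$ and those of the lift $\tilde s(\tilde x)$ of
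$x'$. We use two kinds of steps.

\smallskip
\noindent\emph{Crossing steps.}
Let $(x,y)$ and $(x',y')$ be pairs of intersecting curves in minimal
position, and suppose $s$ carries the classes of $x,y$ to those of
$x',y'$. Mark $x\cap y$ and $x'\cap y'$. The crossing of $\tilde x$ with
$\tilde y$ corresponds to the crossing of $\tilde s(\tilde x)$ with
$\tilde s(\tilde y)$. Exchanging the curves gives a step from $y$ to $y'$.

\smallskip
\noindent\emph{Twist steps.}
Let $s=\DT{c}$ with $n=i(c,x)>0$, and let $x,x'$ be in minimal position.
Consider first the standard model. In it $x$ crosses an annulus
$\mathcal A=[0,1]\times\R/\Z$ about $c$ in $n$ arcs $[0,1]\times\{\theta\}$,
and
\[
 T(r,\theta)=(r,\theta+\chi(r)),
\]
where $\chi$ increases from $0$ to $1$, has positive derivative on
$(0,1)$, and is infinitely flat at the endpoints. The curves $x$ and
$T(x)$ cross $n(n-1)$ times inside $\mathcal A$ and share $n$ arcs outside
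it. Perturb $T(x)$ in disjoint thin disks around the shared arcs, so that
each disk contains at most one crossing. Since $i(x,\DT{c}(x))=n^2$
\cite[Proposition~3.2]{FarbMargalit2012}, each disk contains exactly one,
and the resulting pair is in minimal position. We may therefore identify
it with $(x,x')$. Mark these $n$ crossings on both curves, and let each
correspond to itself.

The marked points do not depend on the identification. For a component
$R$ of the complement of the lifts of $c$ in $\HH^2$, let $T_R$ be the lift
of $\DT{c}$ fixing $R$. The marked points of $\tilde x$ are the points
\begin{equation}\label{eq:marked}
 \tilde x\cap T_R(\tilde x),
\end{equation}
one for each region $R$ that $\tilde x$ traverses, in the order of
traversal. Each gap thus belongs to one lift of $c$.

\smallskip
A \emph{cross-cut} of $x$ is an embedded arc $V$ transverse to $x$, with
endpoints on $x$, such that a lift of $V$ meets each lift of $x$ at most
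once. The points of $V\cap x$ divide it into \emph{pieces}. Given a step,
we say that cross-cuts $V$ of $x$ and $V'$ of $x'$ \emph{match} if the
following hold.
\begin{itemize}
\item They avoid the marked points and meet each gap at most once.
\item For suitable lifts $\tilde s,\tilde V,\tilde V'$, the gaps met by
$\tilde V$ correspond, in order, to the gaps met by $\tilde V'$.
\item For a twist step, the gaps met by $\tilde V$ all belong to one lift
of $c$.
\end{itemize}
The diffeomorphisms in the next two lemmas will have a lift, in the class
$\tilde s$, that carries $\tilde V$ to $\tilde V'$.

\begin{lemma}\label{lem:crossing}
For a crossing step, let $V,U,V',U'$ be cross-cuts of $x,y,x',y'$. Suppose
that $V$ is disjoint from $y\cup U$, that $U$ is disjoint from $x$, and
likewise with primes. If $V$ matches $V'$ and $U$ matches $U'$, then some
representative of $s$ carries $x,y,V,U$ to $x',y',V',U'$.
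\end{lemma}

\begin{proof}
Choose a representative carrying $(x,y)$ to $(x',y')$. It takes each gap
to the corresponding gap. After sliding along the gaps, it takes the
endpoints of each piece of $\tilde V$ or $\tilde U$ to those of the
corresponding piece of $\tilde V'$ or $\tilde U'$. The complementary
regions of the lifts of $x'\cup y'$ are simply connected. So, in each
complementary region of $x'\cup y'$, we have two systems of disjoint arcs
which are homotopic relative to their endpoints. An ambient isotopy of the
region carries one system to the other.
\end{proof}

An annular twist cannot make a curve transverse to its image if the curve
leaves the annulus. For twist steps we therefore allow a small change in
$x'$.

\begin{lemma}\label{lem:twist}
For a twist step, let $V,V'$ be matching cross-cuts of $x,x'$, with $V$
disjoint from $x'\cup V'$ and $V'$ disjoint from $x$. Then there are a
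diffeomorphism $\psi$, supported in arbitrarily small disks around the
marked points, and an annular twist $\tau$ about $c$, such that
$\tau(x)=\psi(x')$ and $\tau(V)=V'$.
\end{lemma}

\begin{proof}
Use the standard model. Each thin disk meets $x\cup x'$ in a cross, so an
isotopy preserving $x$ and $x'$ shrinks these disks as close to the marked
points as we like. Conjugate the model by this isotopy. Then
$x''=T(x)$ equals $\psi(x')$ for some $\psi$ supported in the disks, and
the disks miss $V$ and $V'$.

We next move $V$ and $V'$ into $\mathcal A$. By the matching conditions,
the endpoints of all pieces of $\tilde V$ lie in the interior of one lift
$\tilde{\mathcal A}$. In the coordinates $(\chi(r),\theta)$, each lift of
$x$ or $x''$ that meets $\tilde{\mathcal A}$ crosses it in a single
straight segment. No such lift separates the endpoints of a piece. Hence
the straight segment joining these endpoints lies in the same
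complementary region of the lifts of $x\cup x''$ as the piece does. The
same holds for $V'$. Two of these straight segments cannot cross, since
their endpoints would then be linked on the boundary of a simply connected
region, and the original pieces would cross too.

As in Lemma~\ref{lem:crossing}, an ambient isotopy preserving $x$ and $x''$
now carries $V\cup V'$ into the interior of $\mathcal A$. Conjugating the
model by its inverse, we may assume that $V$ and $V'$ lie there. The arcs
$T(V)$ and $V'$ meet the same components of $x''\cap\mathcal A$, once each,
and pass through the same complementary rectangles. So there is a
diffeomorphism $v$, supported in $\mathcal A$ and preserving each of these
components, with $vT(V)=V'$. Take $\tau=vT$.
\end{proof}

\section{An invariant graph}

Let $C\subset\Sigma_g$ be empty, a nonseparating curve, or, if $g\geq3$, a
pair of disjoint curves with connected complement. Put
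$Y=\Sigma_g\setminus C$. Consider a graph $G=x\cup V$, where $x$ is a curve
and $V$ is a cross-cut. Its \emph{edges} are the components of
$x\setminus V$, and its \emph{faces} are the components of
$\Sigma_g\setminus G$. We say that $G$ \emph{fills $Y$} if its faces are
disks, except for one annulus isotopic to a neighborhood of each component
of $C$, and if every edge has a disk face on at least one side.

\begin{proposition}\label{prop:graph}
Let $W$ be a product of right-handed Dehn twists and commutators which
equals, in $\M(\Sigma_g)$, a product of powers of twists about the
components of $C$. Then the twists in $W$ can be represented by annular
twists, and the entries of the commutators by diffeomorphisms, so that the
resulting product $w$ has the following property. For some graph
$G=x\cup V$ filling $Y$, the map $w$ is the identity near $V$ and preserves
every edge.
\end{proposition}

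The proof takes the rest of this section. We first work with a lamination,
in order to find the position of $V$, and then approximate the lamination
by a curve.

\subsection*{The lamination}
Almost every measured geodesic lamination on $Y$ is minimal and uniquely
ergodic, with complementary regions that are ideal triangles and
once-punctured monogons \cite{Masur1982,PennerHarer1992}. A mapping class
of $Y$ fixing such a lamination is pseudo-Anosov or periodic. In either
case it fixes only a null set of them, unless it fixes every curve in $Y$.

We can thus choose a minimal geodesic lamination $\lambda\subset Y$ of this
type whose stabilizer in $\M(\Sigma_g)$ fixes every curve in $Y$. For our
choices of $C$, this stabilizer is generated by the twists about $C$,
together with the hyperelliptic involution if $g=2$. Any two of its
elements have commuting smooth representatives. Since $\lambda$ has a
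complementary region with an odd number of spikes, it is not orientable.

Since $\lambda$ is minimal, it is a Hausdorff limit of simple closed
geodesics \cite[Section~4.2]{CanaryEpsteinGreen1987}. Two distinct
translates of $\lambda$ by $\M(\Sigma_g)$ have no common leaf. They must
cross, because the complementary regions of each are disks and annuli. By
compactness and minimality, their crossing angles are bounded below, and
each cuts the leaves of the other into arcs of bounded length.

\subsection*{The cycle of laminations}
Read $W$ from right to left, applying each letter to the current translate
of $\lambda$. We make two reductions along the way.

If a twist fixes the current lamination, set it aside. Its curve is
nullhomotopic or is a component of the current translate of $C$.

Suppose we reach a commutator $[A,B]$, with current lamination $\mu_0$. Put
\[
 \mu_1=B^{-1}\mu_0,\quad \mu_2=A^{-1}\mu_1,\quad
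 \mu_3=B\mu_2,\quad \mu_4=A\mu_3.
\]
The four letters act on ordered pairs by
\begin{equation}\label{eq:pairs}
\begin{aligned}
 B^{-1}&\colon(\mu_0,\mu_3)\mapsto(\mu_1,\mu_2),&\qquad
 A^{-1}&\colon(\mu_1,\mu_4)\mapsto(\mu_2,\mu_3),\\
 B&\colon(\mu_2,\mu_1)\mapsto(\mu_3,\mu_0),&
 A&\colon(\mu_3,\mu_2)\mapsto(\mu_4,\mu_1).
\end{aligned}
\end{equation}
The two members of each pair are distinct exactly when neither
$P=BAB^{-1}$ nor $Q=B[A,B]$ fixes $\mu_0$. The elements $P,Q$ generate the
same group as $A,B$. If both fix $\mu_0$, represent $A,B$ by commuting
diffeomorphisms and discard the commutator. If just one does, replace
$(A,B)$ by $(AB,B)$ or $(A,BA)$. These moves change $(P,Q)$ to $(QP,Q)$ and
$(P,PQ)$, so after one of them neither element fixes $\mu_0$. The moves
preserve the commutator in the free group, so representatives of the new
pair give representatives of the old pair with the same commutator.

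Let $s_1,\dots,s_m$ be the remaining letters in order of application, and
put $\lambda_j=s_j\cdots s_1(\lambda)$. The product $s_m\cdots s_1$ is
still a product of powers of twists about $C$, so
$\lambda_m=\lambda_0=\lambda$. We read indices modulo $m$. Clearly
$m\neq1$. Also $m\neq2$. Indeed, by \cite[Theorem~1]{Margalit2002}, if a
product of two twists equals a multitwist, then either the two sides agree
letter by letter or the relation is a lantern relation. In the first case
both twists would have been set aside. In the second, the curves of the
multitwist would have disconnected complement. The case $m=0$ needs only
the last subsection, so assume for now that $m\geq3$.

Call two indices \emph{linked} if they are the indices $j-1,j$ of a twist
$s_j$, or the indices of a pair in \eqref{eq:pairs}. Within a commutator
the links form the path $\mu_0,\mu_3,\mu_2,\mu_1,\mu_4$. Thus each index is
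linked to exactly two others, and linked laminations are transverse.

Replace each $\lambda_j$ by $\Lambda_j=\phi_j(\lambda_j)$, where the
diffeomorphisms $\phi_j$ are $C^1$-close to the identity. By uniform
transversality, two lifted leaves of linked laminations still cross once
if their endpoints alternate, and are disjoint otherwise. We can arrange
that
\begin{equation}\label{eq:triple}
 \Lambda_i\cap\Lambda_j\cap\Lambda_k=\varnothing
 \qquad\text{when $i,k$ are the two indices linked to $j$.}
\end{equation}
To see this, recall from \cite{BirmanSeries1985} that there are
$\alpha>0$ and a polynomial $p$ such that, for every $n$, the union of all
complete simple geodesics is covered by $p(n)$ strips of bounded length and
width $O(e^{-\alpha n})$. Hence $\Lambda_i\cap\Lambda_j$ is covered by
$O(p(n)^2)$ disks of radius $O(e^{-\alpha n})$. Choose the $\phi_j$
independently at random from a finite-dimensional family whose evaluation
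map at each point is a submersion. The probability that $\Lambda_k$ meets
one of these disks is $O(p(n)^3e^{-\alpha n})$, which tends to zero.

\subsection*{A closed trajectory}
Each letter $s_j$ defines a step from $\Lambda_{j-1}$ to $\Lambda_j$, with
marked points as in Section~\ref{sec:one}. For a letter of a commutator, we
mark the crossings with the second members of the pairs in
\eqref{eq:pairs}. Their order along a leaf is determined at infinity, so it
is preserved.

For a twist we use \eqref{eq:marked}, with leaves in place of curves.
Approximation by curves shows that these points exist and have the stated
order on both leaves, since leaves of transverse laminations cannot be
equal or asymptotic. Consecutive marked points are distinct, because the
leaves defining them differ by a nontrivial deck transformation. They vary
continuously with the intervening point of $\lambda_{j-1}\cap c$, so the
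gap lengths are bounded above and below.

In both cases the marked points form a closed set, the gaps have bounded
length, and the correspondence is continuous. Extend it affinely in
arclength over each gap. This gives a homeomorphism
$h_j\colon\Lambda_{j-1}\to\Lambda_j$ whose lifts act on leaves as the lifts
of $s_j$ do.

Choose a component $\tilde Y$ of the preimage of $Y$ in $\HH^2$. Choose
lifts $\tilde s_j$ whose product commutes with the stabilizer of
$\tilde Y$; this is possible since $s_m\cdots s_1$ is a multitwist about
$C$. The corresponding lift of $h_m\cdots h_1$ preserves every leaf over
$\tilde Y$, with its orientation. Its displacement along the leaves is
therefore a continuous vector field tangent to $\Lambda_0$. Since
$\Lambda_0$ is not orientable, this field vanishes at some point $p_0$. Put
$p_j=h_j\cdots h_1(p_0)$. This trajectory closes up in $\HH^2$.

The step arriving at $\Lambda_0$ and the step leaving it have their marked
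points on different linked laminations. By \eqref{eq:triple}, $p_0$ is
unmarked for at least one of these steps. So for some $k$, the points
$p_{k-1}$ and $p_k$ lie in corresponding open gaps of the $k$-th step.

Choose $q_k$ close to $p_k$ on the same leaf, and define
$q_j=h_j(q_{j-1})$ for $j=k+1,\dots,k+m-1$. A linked lamination meets a
leaf in a closed nowhere dense set. Hence we can arrange that each $q_j$
avoids both laminations linked to $\Lambda_j$. The last point
$q_{k+m-1}=q_{k-1}$ is close to $p_{k-1}$ on the same lifted leaf. It
follows that for every $j$, including $j=k$, the lifted points
$\tilde q_{j-1}$ and $\tilde q_j$ lie in corresponding gaps.

Take a short transverse arc $V_0$ through $q_0$, with endpoints off
$\Lambda_0$. The leaves meeting $\tilde V_0$ are those lying between two
leaves close to the leaf through $\tilde q_0$. So there are short
transverse arcs $V_j$ through $q_j$, with endpoints off $\Lambda_j$ and
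$V_m=V_0$, such that $\tilde s_j$ carries the leaves meeting
$\tilde V_{j-1}$ to those meeting $\tilde V_j$, in order. If $V_0$ is short
enough, then by continuity the following hold.
\begin{enumerate}
\item Each $V_j$ is disjoint from $\Lambda_i\cup V_i$ for $i$ linked to $j$.
\item On corresponding leaves, $\tilde V_{j-1}$ and $\tilde V_j$ meet
corresponding gaps. For a twist about $c$, the gaps met by
$\tilde V_{j-1}$ belong to one lift of $c$.
\item Each $V_j$ meets each gap at most once.
\end{enumerate}
For (3), note that there are no closed leaves, so the return time to $V_j$
tends to infinity as $V_j$ shrinks, while the gaps have bounded length.

\subsection*{Passing to curves}
Let $x$ be a simple closed geodesic Hausdorff close to $\lambda$. Let $x_j$
be the image under $\phi_j$ of the geodesic in the class
$s_j\cdots s_1(x)$. Then $x_m=x_0$. As $x\to\lambda$, the lifts of $x_j$
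converge to the lifted leaves of $\Lambda_j$, in the $C^1$ sense on compact
sets. So for $x$ close enough, linked curves are in minimal position, and
\eqref{eq:triple} and (1) hold with $x_j$ in place of $\Lambda_j$. Also
$\tilde s_j$ carries the lifts of $x_{j-1}$ meeting $\tilde V_{j-1}$ to the
lifts of $x_j$ meeting $\tilde V_j$.

The marked points of the curves, with their correspondence, converge to
those of the laminations. This gives (3) and the second part of (2) for the
curves. Suppose the first part of (2) failed along a sequence
$x\to\lambda$. Then some marked point would lie on one side of
$\tilde V_{j-1}$, with its partner on the other side of $\tilde V_j$. These
points stay in a compact set, since the correspondence preserves order and
is correct at marked points a bounded distance away on either side. They
would therefore subconverge to marked points of the laminations. By (1) the
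limits are not on $\tilde V_{j-1}$ or $\tilde V_j$, and this contradicts (2)
for the laminations.

Fix such an $x$, trim each $V_j$ to its outermost points on $x_j$, and put
$G_j=x_j\cup V_j$. The cross-cuts $V_{j-1}$ and $V_j$ now match for every
$j$.

\subsection*{The representatives}
For a commutator, number the graphs as in \eqref{eq:pairs}.
Lemma~\ref{lem:crossing} gives representatives
\[
 b\colon(G_1,G_2)\mapsto(G_0,G_3),\qquad
 a\colon(G_2,G_3)\mapsto(G_1,G_4).
\]
Then $[a,b]$ carries $G_0$ to $G_4$. For a twist $s_j$,
Lemma~\ref{lem:twist} gives an annular twist carrying $G_{j-1}$ to
$\psi_j(G_j)$. By \eqref{eq:triple}, we can take the support of $\psi_j$ so
small that it misses the other graph linked to $G_j$, both before and after
that graph is itself modified. Replace $G_j$ by $\psi_j(G_j)$. If the next
factor is a twist, conjugate its representative by $\psi_j$. If it is a
commutator, replace its $b$ by $\psi_jb$. Every letter now carries
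$G_{j-1}$ to $G_j$.

The product $w$ of these representatives preserves $G=G_0$. It has a lift
preserving $\tilde V_0$ and each oriented lift of $x_0$ through
$\tilde V_0$. Hence $w$ fixes $V_0\cap x_0$ and preserves each edge. There
is then a diffeomorphism $v$, supported in a thin rectangle around $V_0$
and preserving $x_0$, which equals $w^{-1}$ near $V_0$. Compose the
representative of $s_m$ with $v$ on the left. If $s_m$ is a twist, the
result is still an annular twist, since its annulus contains $V_0$. If
$s_m$ is the letter $A$ of a commutator, this does not change $a^{-1}$ near
the graph $G_1$ of that commutator, which is linked to $G$ and so misses
$V_0$. In either case the new product is the identity near $V_0$.

\subsection*{The faces}
If $m=0$, put $\Lambda_0=\lambda$, take any short transverse arc $V_0$
meeting $\lambda$ with endpoints off $\lambda$, and form $G$ as above. In
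all cases, the arcs of $\Lambda_0\setminus V_0$ fall into finitely many
parallel families, and each family is infinite. Thickening $V_0$ and
attaching one band for each family gives a connected subsurface $N$ which
contains $\Lambda_0$ and can be isotoped off $C$. The complementary regions
of $\Lambda_0$ are disks and annuli about $C$, so the same is true of $N$.

For $x$ close to $\lambda$, each edge of $G$ runs along one band, and each
band contains at least two edges. Adjacent edges in a band bound a
rectangular face, and the union of $G$ with these faces has a neighborhood
isotopic to $N$. So $G$ fills $Y$.

Finally, consider a twist that was set aside at index $j$. Its curve can be
isotoped into a face of $G_j$. Represent it by an annular twist supported
in that face. This does not change $w$ near $G$, and
Proposition~\ref{prop:graph} follows. \qed

\section{Proof of the main theorem}

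\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ consist of the distinct essential curves among $c_1,c_2$, and write
\eqref{eq:factorization} as $\DT{c_1}\DT{c_2}W=1$. Apply
Proposition~\ref{prop:graph} to $W$. By Lemma~\ref{lem:dictionary}, it is
enough to find annular twists $\tau_1,\tau_2$ about $c_1,c_2$ with
$\tau_1\tau_2w=1$.

The map $w$ preserves each edge and is the identity near its ends. So it
agrees near that edge with a diffeomorphism supported in a thin open
rectangle around a subarc of the edge. Take these rectangles to be
disjoint, let $E$ be their union, and let $u$ be the product of these
diffeomorphisms. Then
\begin{equation}\label{eq:split}
 w=uw',
\end{equation}
where $u$ is supported in $E$ and $w'$ is the identity near $G$. Thus $w'$
is compactly supported in the union of the faces.

We will use the fact that a closed annulus and finitely many closed disks,
all pairwise disjoint, lie in a larger annulus: join the disks to the
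annulus by thin bands. The factors supported in the disks are trivial in
the mapping class group of the larger annulus.

In case (a), let $\theta$ be an annular twist about $c_2$ supported in the
annular face, away from $E$. Put
\begin{equation}\label{eq:choice}
 \tau_1=(w')^{-1}\theta^{-1},\qquad \tau_2=\theta u^{-1}.
\end{equation}
Then $\tau_1\tau_2w=1$, and $\tau_2$ is an annular twist about $c_2$. The
map $\tau_1$ is supported in the faces, and so in an annulus about $c_1$.
Its class in $\M(\Sigma_g)$ is $\DT{c_1}$, which has infinite order, so it
is an annular twist too.

In case (b), write $w'=w_2w_1$, where $w_2$ is supported in the annular
face $F$ about $c_2$ and $w_1$ is supported in the other faces. Put
\[
 \tau_1=w_1^{-1},\qquad \tau_2=(uw_2)^{-1}.
\]
No edge has $F$ on both sides, so $F\cup E$ is a disjoint union of an open
annulus and open disks. Hence each $\tau_i$ is supported in an annulus
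about $c_i$, and represents a power of $\DT{c_i}$. Since $\tau_1\tau_2$
represents $\DT{c_1}\DT{c_2}$, both exponents are one.

In case (c), choose two small disjoint disks in the faces on which $u$ and
$w'$ are the identity. Let $\theta_1,\theta_2$ be annular twists about
small circles in these disks. If $c_1$ is nonseparating, use
\eqref{eq:choice} with $\theta=\theta_2$ and argue as in case (a). If $c_1$
is nullhomotopic, all faces are disks, and we use
$\theta=\theta_2\theta_1^{-1}$. We take the two small disks so close to $V$
that they miss closed disks containing the supports of $u$ and $w'$. Then
each $\tau_i$ is the product of $\theta_i$ with maps supported in disjoint
disks away from it, and so is an annular twist.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blowup}]
Hurwitz moves bring a nonseparating vanishing cycle, if there is one, to
the first position. So the stated blow-ups produce a factorization as in
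case (c). For the last claim, perturb the symplectic form to have rational
class and apply Donaldson's theorem \cite{Donaldson1999}. For pencils of
large degree the fiber genus is at least two. Blow up the base points and
two further points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(i) Blow up two points of the surface, with exceptional curves $E_1,E_2$.
For large $k$ the class $kL-2E_1-2E_2$ is very ample. By Bertini's theorem
it contains a smooth connected curve transverse to $E_1$ and $E_2$. The
image of this curve is an irreducible member of $|kL|$ with exactly two
nodes. Take a general pencil through it and perturb this to a Lefschetz
pencil. The two nodes give consecutive vanishing cycles which are disjoint
and have connected complement, and the genus is at least three for large
$k$. So case (b) applies. The Lefschetz pencils form a connected open
subset of the space of lines in $|kL|$, so they all give isomorphic smooth
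fibrations.

(ii) Write the factorization as $\DT{c}R=1$ with $c$ nonseparating. The
fiber sum has factorization $\DT{c}R\,\DT{c}R=1$. The product
$R=\DT{c}^{-1}$ fixes $c$, so moving the second $\DT{c}$ across the first
copy of $R$ gives $\DT{c}\DT{c}RR=1$. Case (a) applies.

(iii) For every $g\geq3$, Baykur and Hirose construct a fibration over
$\Sigma_2$ with handlebody monodromy and a factorization of the form
\[
 \DT{a}\,[A_1,\DT{z}]\,[A_2,B_2]=1,
\]
where $a$ is nonseparating and disjoint from $z$
\cite[Section~4]{BaykurHirose2026}. Pull it back by a double cover
$\Sigma_3\to\Sigma_2$ in which the generating loop with monodromy $\DT{z}$
lifts to an arc. This arc and the two lifts of the vanishing path form an
embedded arc joining the two critical values. Since $\DT{z}(a)=a$, the two
vanishing cycles agree along it, and case (a) applies. Adding trivial
commutators gives every $h\geq3$. These fibrations are not holomorphic by
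\cite[Corollary~2]{BaykurHirose2026}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bundles}]
Apply Proposition~\ref{prop:graph} with $C=\varnothing$ and
$W=[A_1,B_1]\cdots[A_h,B_h]$. In \eqref{eq:split}, each of $u$ and $w'$ is
supported in finitely many disjoint disks, and so in a single disk. The
identity $(w')^{-1}u^{-1}w=1$ defines a flat connection away from the
fibers through $p$ and $q$. By Remark~\ref{rem:point} and the gluing
argument of Lemma~\ref{lem:dictionary}, it can be chosen to extend over
$X\setminus\{p,q\}$.
\end{proof}

\begin{remark}
The twists $\tau_i$ are supported in annuli, but they need not be conjugate
to the standard model $T$. Likewise, we make no claim about the foliation
at the critical points themselves. It would be interesting to know which
Lefschetz fibrations have a lift \eqref{eq:lift} in which every twist is
standard.
\end{remark}

\end{document}
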